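\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\Z{\mathbf Z}
\def\T{\mathbf T}
\def\R{\mathbf R}
\def\E{\mathsf E}
\def\Prob{\mathsf P}
\def\K{\mathcal K}
\def\B{\mathbf B}
\def\eps{\varepsilon}
\DeclareMathOperator{\Lim}{Lim}
\newenvironment{st}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}

\begin{document}
\title{Flat polynomials, the spectrum of Sidon automorphisms
and tensor roots of the planar shift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every Sidon automorphism is shown to have singular spectrum without the group
property. No condition on the growth of its parameters is needed, and the
spectral types of all its tensor powers are determined. The Sidon condition
cannot be replaced by dissipativity of the square: we construct a continuum of
spectrally non-isomorphic rank-one automorphisms with simple absolutely
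continuous spectra, all of whose pairwise products are isomorphic to the planar
shift. One of them has simple Lebesgue spectrum.

Bibliography: 15 titles.
\end{abstract}

\section{Introduction}

\textbf{Flat polynomials.} Let $\T=\R/\Z$ and $e(t)=e^{2\pi it}$, and let
$\lambda$ denote the Haar probability measure on a torus. For a finite nonempty
set $S\subset\Z^d$ put
$$F_S(\xi)=\frac1{|S|}\Big|\sum_{s\in S}e(s\cdot\xi)\Big|^2,\qquad \xi\in\T^d .$$
A sequence of sets $S_j\subset\Z$, $|S_j|\ge2$, is \emph{flat} if $F_{S_j}\to1$
in measure, or equivalently in $L_1$. The spectral measure of a rank-one
automorphism is an infinite product of such functions, which led Bourgain
\cite{B} to ask whether flat sequences exist. A set is \emph{Sidon} if its
nonzero differences are all distinct. This paper rests on two facts. Sidon sets
are never flat (Lemma 3.1), but sets in which almost all differences are
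distinct can be flat (Theorem 5.1).

\medskip
\textbf{The spectrum of Sidon automorphisms.} Ryzhikov \cite{R24} proved
singularity of the spectrum for \emph{simple} Sidon automorphisms, in which each
spacer is much larger than the preceding one; see also \cite{DE}. In \cite{R26}
he determined which tensor powers are singular for a subclass of these, where
the numbers of columns $r_j$ are constant on blocks of prescribed length. For a
general rank-one automorphism singularity is known when $\sum r_j^{-2}=\infty$
\cite{KR}. Theorem 3.2 removes all such restrictions in the Sidon class.

\emph{The spectral type $\sigma$ of every Sidon automorphism is singular, and
$\sigma\perp\sigma*\sigma$. The power $\sigma^{*n}$ is singular if
$\sum r_j^{2-2n}=\infty$ and is equivalent to $\lambda$ otherwise.}

\medskip
\textbf{Roots of the planar shift with absolutely continuous spectrum.} By the
planar shift we mean a nonzero translation of $\R^2$ with Lebesgue measure. The
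main theorem of \cite{R24} gives a continuum of spectrally different rank-one
automorphisms whose pairwise products are isomorphic to this shift. All of them
have singular spectrum, and one might expect the same of every rank-one
automorphism with dissipative square. Theorem 6.1 shows that this is false.

\emph{There are rank-one automorphisms $T_t$, $0<t\le1$, of an infinite measure
space such that all $T_s\times T_t$ are isomorphic to the planar shift, and the
spectral type of $T_t$ is the restriction of $\lambda$ to a set of measure $t$.}

\medskip
\textbf{The Banach problem.} The automorphism $T_1$ is ergodic and conservative
and has simple Lebesgue spectrum. It solves the Banach problem for infinite
measure (see the discussion in \cite{Rt}), and does so in rank one. For a
probability space a smooth example is given in \cite{O1}; for flows see
\cite{Pr}. The automorphisms $T_t$, $t<1$, answer the question in \cite{R26}
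whether a spectrum can be absolutely continuous without being Lebesgue.

The preprint \cite{A} claims a conservative example with simple Lebesgue
spectrum, based on the flatness of Singer sets. These sets are Sidon, so
Lemma 3.1 rules out their flatness. The $L_1$-norms associated with dense Sidon
sets are also studied by Sanders \cite{S}.

\medskip
\textbf{Sources of the methods.} Section 4 follows the scheme of OpenAI's
construction of ultraflat polynomials with coefficients $\pm1$ \cite{O2}:
quadratic phases are substituted into a function with nonparallel frequencies,
the volumes of the resulting frequency boxes are prescribed, and the boxes are
packed. We adapt this scheme to coefficients $0,1$ and to a nonconstant modulus.
It gives no control of repeated differences. That control comes in \S5 from
lines over finite fields and a martingale representation. The dummy stages in
\S6 are taken from \cite{R24}.

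\section{Auxiliary statements. Rank-one constructions}

A rank-one construction is given by heights $h_j$ and finite sets
$S_j\subset\Z$ with $\min S_j=0$, gaps at least $h_j$, and
$\max S_j+h_j\le h_{j+1}$. The tower $X_j$ consists of disjoint intervals
$T^lE_j$, $0\le l<h_j$, called levels, and
$$E_j=\bigsqcup_{s\in S_j}T^sE_{j+1}.$$
The set $\bigsqcup_{0\le l<h_j}T^{s+l}E_{j+1}$ is the \emph{column} $s$ of $X_j$.
We write $r_j=|S_j|$ and $F_j=F_{S_j}$, and assume $r_j\ge2$ until \S6. The
automorphism $T$ preserves Lebesgue measure $\mu$ on $X=\bigcup X_j$.

We use the following standard facts (see \cite{B,CN,KR}). The automorphism $T$
is ergodic. The cyclic spaces of the functions $1_{E_j}$ increase to
$L_2(\mu)$, so its spectrum is simple. The normalized spectral measures
$\sigma_j$ of these functions satisfy
\begin{equation}\label{riesz}
\sigma_j=F_j\,\sigma_{j+1}=\lim_{N\to\infty}F_jF_{j+1}\cdots F_N\,\lambda
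\quad\text{(weak limit)},
\end{equation}
and any product of the $F_i$ over finitely many distinct indices has
integral $1$. Thus $T$ has spectral type $\sigma=\sum2^{-j}\sigma_j$. Since
$\sigma_j\ll\sigma_{j+1}$, the type $\sigma^{*n}$ of $T^{\otimes n}$ is
equivalent to $\sum_{j\ge j_0}2^{-j}\sigma_j^{*n}$ for any $j_0$.

As in \cite{R24}, the construction is \emph{Sidon} if, for all $j\ge j_0$ and
$h_j<m\le h_{j+1}$, the set $T^mX_j$ meets at most one column of $X_j$. We may
assume $h_{j_0}\ge2$. Put $D_j=\{a-b:\ a,b\in S_j,\ a\ne b\}$.

\begin{st}{Lemma 2.1}
For a Sidon construction the following hold.

{\rm(a)} For $j\ge j_0$, the $r_j(r_j-1)$ differences forming $D_j$, together
with $0$, lie at mutual distances at least $h_j$.

{\rm(b)} An integer has at most one representation as a finite sum
$\sum_{j\ge j_0}d_j$ with $d_j\in D_j\cup\{0\}$.
\end{st}

Proof. Let $a,b,a',b'\in S_j$ and $0<a-b\le a'-b'\le a-b+2h_j-2$. The number
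$m=a-b+h_j-1$ lies in $(h_j,h_{j+1}]$, and $T^mX_j$ meets both columns $a$ and
$a'$. Hence $a=a'$. It follows that the differences are distinct and that
\begin{equation}\label{near}
x,y\in D_j\cup\{0\},\quad 0<x-y\le2h_j-2\quad\Longrightarrow\quad x-y\in D_j .
\end{equation}
Elements of $D_j$ have modulus at least $h_j$, so (a) follows.

Suppose two representations of an integer differ, and let $j+1$ be the last
index at which they do. Clearly $j\ge j_0$. By \eqref{near} some positive
$d\in D_{j+1}$ has the form
$$d=(u-v)+(u'-v'),\qquad u,v,u',v'\in S_{j_0}+\dots+S_j .$$
The levels of $X_{j+1}$ numbered $u,v,u',v'$ lie in $X_j$. We may assume that
$m=u-v\ge d/2$.

The map $T^d$ carries one column of $X_{j+1}$ onto another. If
$d<h_{j+1}+h_j$, then $T^{h_{j+1}}X_j$ would therefore meet every column of
$X_j$. So $d\ge h_{j+1}+h_j$, and $h_j<m<h_{j+1}$. Now $T^m$ carries level $v$
onto level $u$, and a part of level $u'$ into level $v'$. Hence the levels $u$
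and $v'$ lie in one column of $X_j$. This gives
$d=(u-v')+(u'-v)<h_j+h_{j+1}$, a contradiction. The lemma is proved.

\medskip
By \eqref{riesz} and (b), for $j\ge j_0$ we have
\begin{equation}\label{coef}
\widehat\sigma_j\Big(\sum_{i\ge j}d_i\Big)=\prod_{i:\,d_i\ne0}r_i^{-1},
\qquad d_i\in D_i\cup\{0\},
\end{equation}
and all other Fourier coefficients of $\sigma_j$ vanish. The next lemma is the
argument that Peyri\`ere \cite{P} used for classical Riesz products.

\begin{st}{Lemma 2.2}
Let real functions $Y_i$ be uncorrelated with respect to each of two probability
measures. Suppose that both variances of $Y_i$ are at most $V_i$ and that its
two means differ by $\Delta_i$. If $\sum\Delta_i^2/V_i=\infty$, then the
measures are mutually singular.
\end{st}

Proof. The two means of $\sum_{i\le N}\Delta_iY_i/V_i$ differ by
$K_N=\sum_{i\le N}\Delta_i^2/V_i$, and both variances are at most $K_N$. Apply
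Chebyshev's inequality and let $N\to\infty$.

\medskip
\textbf{Projection to $\Z$.} Put $\pi_q(x)=x_1+qx_2+\dots+q^{d-1}x_d$. For
large $q$ this map is injective on any given finite set $S\subset\Z^d$, and then
$F_{\pi_qS}(\xi)=F_S(\xi,q\xi,\dots,q^{d-1}\xi)$. For measurable $A\subset\T$
and continuous $\varphi$,
\begin{equation}\label{proj}
\int_A\varphi(\xi,q\xi,\dots,q^{d-1}\xi)\,d\xi\ \to\
\int_{A\times\T^{d-1}}\varphi\,d\lambda,\qquad q\to\infty .
\end{equation}
For characters this is the Riemann--Lebesgue lemma, and the general case follows
by uniform approximation. Hence approximations in measure involving finitely
many functions $F_S$ and the function $1_A(\xi_1)$ survive the projection when
$q$ is large.

\section{Singularity of the spectrum of Sidon automorphisms}

A Sidon set in a finite group can be flat; Singer sets are an example. The proof
that this cannot happen in $\Z$ uses the connectedness of the circle.

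\begin{st}{Lemma 3.1}
Let sets $S_j\subset\Z$, $|S_j|\ge2$, have property {\rm(a)} of Lemma 2.1 with
$h_j\to\infty$, and let $\Omega_j=\{|F_{S_j}-1|>1/50\}$. Then for every
nonnegative $q\in L_1(\T)$
$$\liminf_{j\to\infty}\int_{\Omega_j}q\,d\lambda\ \ge\ \frac1{26}\int q\,d\lambda .$$
In particular, $\lambda\{|F_S-1|>1/50\}\ge1/26$ for every finite Sidon set
$S\subset\Z$ with $|S|\ge2$.
\end{st}

Proof. The last assertion follows from the first by taking $S_j=jS$ and $q=1$.
For the first we may assume that $q$ is a trigonometric polynomial and that
$\nu=q\lambda$ is a probability measure. Let $h_j>\deg q$, and drop the index
$j$. The functions $1$ and $e((s-t)\xi)$, where $s,t\in S$ and $s\ne t$, are
orthonormal in $L_2(\nu)$.

We have $F(0)=r\ge2$, while $F_j\lambda\to\lambda$ weakly. By continuity there
are points $\zeta=\zeta_j\to0$ with $F(\zeta)=4r/5$. Choose $|\omega|=1$ such
that $\omega\sum_se(s\zeta)=2r/\sqrt5$, and put
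$$f(\xi)=r^{-1/2}\sum_{s\in S}e(s\xi),\qquad
g(\xi)=\sqrt5\,\omega f(\xi+\zeta)-2f(\xi)=\sum_{s\in S}b_se(s\xi).$$
Then $\sum b_s=0$ and $\sum|b_s|^2=1$. Orthonormality gives
$$\int|g|^2d\nu=1,\qquad\int(|g|^2-1)^2d\nu\le1,$$
$$\int(\operatorname{Im}\bar fg)^2d\nu
=\frac1{4r}\sum_{s\ne t}|b_s-\bar b_t|^2\le\frac12 .$$

Let $G$ be the complement of $\Omega\cup(\Omega-\zeta)$. The identity
$$4\operatorname{Re}\bar fg=5\big(F(\xi+\zeta)-1\big)-4\big(F(\xi)-1\big)+1-|g|^2$$
shows that the norm of $\operatorname{Re}\bar fg$ in $L_2(G,\nu)$ is at most
$(9/50+1)/4<0.3$. Therefore
$$0.98\int_G|g|^2d\nu\le\int_G|\bar fg|^2d\nu\le0.59,\qquad
\int_{\T\setminus G}|g|^2d\nu\ge\frac{39}{98}.$$
Since $\int|g|^4d\nu\le2$, the Cauchy--Schwarz inequality yields
$\nu(\T\setminus G)\ge\frac12(39/98)^2>1/13$. Finally,
$\nu(\Omega-\zeta)-\nu(\Omega)\to0$ because $\zeta\to0$. The lemma is proved.

\begin{st}{Theorem 3.2}
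Let $\sigma$ be the spectral type of a Sidon automorphism, and let $n\ge1$. If
$\sum_jr_j^{2-2n}<\infty$, then $\sigma^{*n}$ is equivalent to $\lambda$. If
$\sum_jr_j^{2-2n}=\infty$, then $\sigma^{*n}\perp\lambda$ and
$\sigma^{*n}\perp\sigma^{*m}$ for all $m>n$. In particular, $\sigma$ is always
singular and $\sigma\perp\sigma*\sigma$.
\end{st}

Proof. Fix $j\ge j_0$.

\textbf{Singularity of $\sigma$.} We show that an absolutely continuous part
would force local flatness (compare \cite{B,AN}). Let $\rho$ be the density of
the absolutely continuous part of $\sigma_j$, and put $q=\min(\rho,1)$. For a
finite set $I$ of indices $i\ge j$ put $F_I=\prod_{i\in I}F_i$. By
\eqref{riesz}, $\sigma_j=F_I\nu_I$, where the probability measure $\nu_I$ is a
weak limit of products of the remaining factors. Hence
$\int\rho/F_I\,d\lambda\le1$. As $x^2\le e^x+e^{-x}$, we get
$$\int q\Big(\sum_{i\in I}\log F_i\Big)^2d\lambda
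\le\int q\,(F_I+1/F_I)\,d\lambda\le2 .$$
The average of $(\sum_{i\in I}x_i)^2$ over all $I\subset\{j,\dots,N\}$ is at
least $\frac14\sum x_i^2$. So $\sum_i\int q\log^2F_i\,d\lambda\le8$, and
therefore $\int_{\Omega_i}q\,d\lambda\to0$. By Lemma 3.1, $q=0$.

\textbf{The convergent case.} This computation appears in \cite{R26}. By
\eqref{coef},
$$\sum_{x\in\Z}\widehat\sigma_j(x)^{2n}
=\prod_{i\ge j}\big(1+(r_i^2-r_i)r_i^{-2n}\big).$$
The product is finite and tends to $1$ as $j\to\infty$. So the measures
$\sigma_j^{*n}$ have densities tending to $1$ in $L_2$, and
$\sigma^{*n}\sim\lambda$.

\textbf{The divergent case.} Let $n<m\le\infty$, where $\sigma_j^{*\infty}$
means $\lambda$. By \eqref{coef}, the functions
$$Y_i=F_i-1=r_i^{-1}\sum_{d\in D_i}e(d\xi),\qquad i\ge j,$$
are uncorrelated with respect to both $\sigma_j^{*n}$ and $\sigma_j^{*m}$.
Their means differ by
$$\Delta_i=(r_i-1)(r_i^{-n}-r_i^{-m})\ge r_i^{1-n}/4 .$$
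If $d\ne d'$ belong to $D_i$, then by Lemma 2.1(b) any representation of $d-d'$
has a nonzero $i$th term. Thus $\widehat\sigma_j(d-d')\le1/r_i$, and both
variances of $Y_i$ are at most $V_i=1+r_i^{2-n}$.

Lemma 2.2 now gives $\sigma_j^{*n}\perp\sigma_j^{*m}$ when $n\ge2$, and also
when $n=1$ and $\sum1/r_i=\infty$. In the remaining case $n=1$ and
$\sum1/r_i<\infty$. Then $\sigma^{*m}\sim\lambda$ for all $m\ge2$, and we
already know that $\sigma\perp\lambda$. The theorem is proved.

\medskip
\textbf{Remark.} The Gaussian automorphism and the Poisson suspension over $T$
have reduced spectral type $\sum_{n\ge1}\sigma^{*n}/n!$. Over a Sidon
automorphism they therefore have singular spectrum exactly when
$\sum_jr_j^{-n}=\infty$ for every $n$.

\section{Realization of averaged polynomials}

We show that any average of functions $F_B$ can be approximated by a single
function $F_S$, with $S$ assembled from distant copies of the sets $B$.

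\begin{st}{Theorem 4.1}
Let $w=\sum_\alpha p_\alpha F_{B_\alpha}$ be a finite convex combination with
$p_\alpha>0$ and $B_\alpha\subset\Z$, and let $R,\eps>0$. For every
sufficiently large $M$ there is a set $S\subset\Z$ with the following
properties.

{\rm(a)} $S$ is a union of translates of the sets $B_\alpha$, called tiles,
lying at mutual distances greater than $R$.

{\rm(b)} The tiles of type $\alpha$ together contain between
$(1-\eps)p_\alpha M$ and $(1+\eps)p_\alpha M$ points.

{\rm(c)} $|F_S-w|<\eps$ outside a set of measure less than $\eps$.
\end{st}

The proof needs two lemmas.

\begin{st}{Lemma 4.2}
For $0<\eta<1$ there are $n\ge2$ and a Riemann integrable function
$\Phi:\T^n\to\{0,1\}$ with mean $\delta\in(0,\eta)$ such that
$\|\Phi-\Psi\|_2^2\le\eta\delta$. Here $\Psi$ is the part of the Fourier series
of $\Phi$ with frequencies in $\{0,\pm1\}^n\setminus\{0\}$.
\end{st}

Proof. Let $Y_n=\sqrt{2/n}\sum_{i\le n}\cos2\pi t_i$, and let $\Phi$ be the
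indicator of $\{Y_n>c\}$, where a standard normal variable exceeds $c$ with
probability $\eta/2$. Then $\delta\to\eta/2$ as $n\to\infty$. The zero frequency
contributes $\delta^2$ to $\|\Phi-\Psi\|_2^2$. So it suffices to show that the
contribution of the frequencies outside $\{0,\pm1\}^n$ tends to zero.

If $\varphi''$ is bounded, then $\varphi(Y_n)$, as a function of $t_i$, is
within $O(1/n)$ of an affine function of $\cos2\pi t_i$. Its frequencies with
$|k_i|\ge2$ thus contribute $O(n^{-2})$ for each $i$, and $O(1/n)$ in total. By
the central limit theorem, $\limsup_n\|\Phi-\varphi(Y_n)\|_2$ is arbitrarily
small for a suitable bounded $\varphi$ of this kind. The lemma is proved.

\medskip
\textbf{Blocks and boxes.} Let $\K=-\K\subset\{0,\pm1\}^n\setminus\{0\}$ consist
of $2J$ row vectors. Two of them are parallel only if they are equal or
opposite. Fix numbers $\gamma_k=\gamma_{-k}>0$ with $\sum_{k\in\K}\gamma_k=1$,
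and smooth positive even functions $v_\alpha$ on $\T^J$ with
$\sum p_\alpha v_\alpha=1$.

A \emph{block} consists of a type $\alpha$, a mass $m>0$ and matrices
$\Theta\in\T^{n\times J}$, $V\in\R^{n\times J}$ such that each of the
\emph{boxes}
$$Q_k=k\Theta+\big\{(s_1(kV)_1,\dots,s_J(kV)_J):\ 0\le s_j\le1\big\}\subset\T^J,
\qquad k\in\K,$$
has volume $\prod_j|(kV)_j|=m\gamma_kv_\alpha(k\Theta)$. Note that
$Q_{-k}=-Q_k$.

\begin{st}{Lemma 4.3}
There is a sequence of finite families of blocks
$(\alpha_b,m_b,\Theta_b,V_b)$ such that

{\rm(i)} $\max_b\|V_b\|\to0$, and the entries of each $\Theta_b$ together with
$1$ are rationally independent;

{\rm(ii)} $\sum_bm_b\varphi(\alpha_b,\Theta_b)\to
\sum_\alpha p_\alpha\int\varphi(\alpha,\Theta)\,d\Theta$ for every continuous
$\varphi$;

{\rm(iii)} the measure of the set of points lying in exactly one box tends
to $1$.
\end{st}

Proof. \textbf{Prescribing the volumes.} This step uses the device of
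\cite[\S4]{O2}. Write $\K=\{\pm k_1,\dots,\pm k_J\}$. Choose $y_j\in\R^n$
orthogonal to $k_j$ and to no other $k_i$. The map
$$(s_1,\dots,s_J)\mapsto\Big(\prod_{j\le J}k_i\cdot(y_j+s_jk_j)\Big)_{i\le J}$$
vanishes at $0$ and has an invertible diagonal derivative there. By the inverse
function theorem and homogeneity, there is a smooth matrix function
$V(\alpha,\Theta)$ with
$\prod_j|(kV(\alpha,\Theta))_j|=\gamma_kv_\alpha(k\Theta)$ for all $k\in\K$.
Thus every triple $\alpha,m,\Theta$ defines a block, with
$V=m^{1/J}V(\alpha,\Theta)$.

\textbf{Random packing.} We use a version of R\"odl's method \cite{Ro}. Fix
$\tau>0$ and an integer $L$. Put $u_i=e^{-i\tau}$ and $U_0=\T^J$. In round
$i=1,\dots,L$ take the blocks of mass $m_i$ given by a Poisson process of pairs
$(\alpha,\Theta)$ with intensity
$$\frac{\tau p_\alpha}{m_i\,u_{i-1}^{J-1}}\
\prod_{j\le J}1_{U_{i-1}}(k_j\Theta)\ d\Theta .$$
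Remove their boxes from $U_{i-1}$ to obtain the symmetric set $U_i$. If the
masses are small, a fixed point almost surely lies on no face of a box, since
the equation of a face has nonzero gradient in $\Theta$.

The masses range over reciprocals of integers. We write $\Lim x=x_0$ if
$$\limsup_{m_1\to0}\ \cdots\ \limsup_{m_L\to0}|x-x_0|=0 .$$
By Fatou's lemma, bounded convergence holds for such limits. Call points
$\xi_1,\dots,\xi_q\in\T^J$ \emph{generic} if they have infinite order and
$\xi_a\ne\pm\xi_{a'}$ for $a\ne a'$. We claim that for all generic points
\begin{equation}\label{nibble}
\Lim\Prob(\xi_1,\dots,\xi_q\in U_i)=u_i^q .
\end{equation}

This is clear for $i=0$. Assume it for $i-1$, write $u=u_{i-1}$, and condition
on $U=U_{i-1}$. Let $\xi\notin\partial U$. As $m_i\to0$, the expected number of
boxes of round $i$ that contain $\xi$ tends to
$$\Lambda(\xi)=\tau u^{1-J}\,1_U(\xi)\sum_{k\in\K}\gamma_k\Gamma_k(\xi).$$
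Here $\Gamma_k(\xi)$ is the probability that $l\Theta\in U$ for all
$l\in\K\setminus\{\pm k\}$, when $\Theta$ is uniform on the fibre
$k\Theta=\xi$. To see this, take $k\Theta$ and $n-1$ rows of $\Theta$ as
coordinates, substitute $k\Theta=\xi-m_i^{1/J}y$, and use
$\sum p_\alpha v_\alpha(\xi)=1$. Dominated convergence applies because each
$l\Theta$ is uniform on $\T^J$ along the fibre, and $\partial U$ is null.

For $l\ne\pm k$ the pair $(k\Theta,l\Theta)$ is uniform on $\T^J\times\T^J$.
Hence the expected number of blocks having two incidences between their boxes
and the points $\xi_a$ is $O(m_i)$. The numbers of boxes containing
$\xi_1,\dots,\xi_q$ therefore converge to independent Poisson variables with
means $\Lambda(\xi_a)$.

Let $\xi$ have infinite order. On the fibre $k\Theta=\xi$, the $J-1$ points
$k_j\Theta$ with $k_j\ne\pm k$ are almost surely generic. Indeed,
$(k_j\pm k_{j'})\Theta$ is either uniform or a nonzero multiple of $\xi$. The
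same holds for the $2J-2$ points given by two independent matrices on the
fibre. By the induction hypothesis,
$$\Lim\E\,\Gamma_k(\xi)=u^{J-1},\qquad\Lim\E\,\Gamma_k(\xi)^2=u^{2J-2}.$$
So $\Lim\E|\Lambda(\xi)-\tau1_U(\xi)|=0$, and \eqref{nibble} follows.

The same argument shows that, with limiting probability $u_{i-1}\tau e^{-\tau}$,
the point $\xi$ lies in $U_{i-1}$ and in exactly one box of round $i$. It is
covered again in a later round with limiting probability $0$, since $\Lambda$
vanishes at points already removed. So the expected measure in (iii) has limit
$$\beta e^{-\tau},\qquad\text{where }\beta=\tau(u_0+\dots+u_{L-1}).$$

Given $U$, the contribution of round $i$ to the sum in (ii) has variance
$O(m_i)$ and mean
$$\tau u^{1-J}\sum_\alpha p_\alpha\int\varphi(\alpha,\Theta)
\prod_j1_U(k_j\Theta)\,d\Theta .$$
The first two moments of this mean are again given by \eqref{nibble}. They show
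that the whole sum converges in probability to
$\beta\sum p_\alpha\int\varphi\,d\Theta$. Finally, $\beta\to1$ as $\tau\to0$
and $\tau L\to\infty$. Choosing suitable realizations proves the lemma.

\medskip
\textbf{Proof of Theorem 4.1.} Fix an integer
$R'>R+2\max\{|x|:x\in\bigcup B_\alpha\}$ and a small $\eta>0$. Constants in
$O(\cdot)$ below depend only on $B_\alpha$, $p_\alpha$ and $R'$. Take $\Phi$ and
$\Psi=\sum_{k\in\K}c_ke(k\cdot t)$ from Lemma 4.2, keeping only the terms with
$c_k\ne0$. Put
$$\gamma_k=\frac{|c_k|^2}{\|\Psi\|_2^2},\qquad
v_\alpha(\xi)=\frac{F_{B_\alpha}(\xi_1)+\eta}{w(\xi_1)+\eta},\qquad
C(y)=\int\Phi(z)\Phi(z+y)\,dz .$$
The function $C$ is continuous and has mean $\delta^2$. Write $\Theta^j,V^j$ for
the columns of $\Theta,V$. By Lemma 4.3 we can fix a family of blocks such that
\begin{itemize}
\item the total mass of type $\alpha$ is within $\eta$ of $p_\alpha$;
\item the points lying in exactly one box have measure at least $1-\eta$;
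\item all sides of boxes are at most $1/2$, and
$|v_\alpha(\xi)/v_\alpha(k\Theta)-1|\le\eta$ on each $Q_k$;
\item for integers $0<|t|\le R'$,
\begin{equation}\label{close}
\sum_bm_b\max\big\{C(t\Theta_b^1+y):\ |y|\le2R'|V_b^1|\big\}\le2\delta^2 .
\end{equation}
\end{itemize}

\textbf{The set $S$.} Now let $M\to\infty$. For a block
$b=(\alpha,m,\Theta,V)$ let $N$ be the integer part of
$\big(mM/(\delta|B_\alpha|)\big)^{1/J}$. On the cube $\{0,\dots,N-1\}^J$ define
$$\theta_b(x)=z_b+\sum_{j\le J}\Big(x_j\Theta^j+\frac{x_j^2}{2N}V^j\Big),\qquad
A_b=\{x:\Phi(\theta_b(x))=1\},\qquad\psi_b=\Psi\circ\theta_b,$$
where $z_b\in\T^n$ is still to be chosen.

The points $\theta_b(x)$ become equidistributed in $\T^n$, uniformly in $z_b$.
Indeed, for nonzero $k\in\Z^n$ the Weyl sum over $x_1$ is $o(N)$. This follows
from (i) if $kV^1=0$, and from van der Corput's second derivative estimate
\cite[Ch.~V, \S4]{Z} otherwise. Hence
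$$|A_b|=(1+o(1))\,\delta N^J,\qquad
\|1_{A_b}-\psi_b\|_{l_2}^2\le(\eta+o(1))\,\delta N^J .$$

Delete from $A_b$ every $x$ such that $x+(t,0,\dots,0)\in A_b$ for some
$0<|t|\le R'$, and call the remaining set $A_b'$. For uniformly random $z_b$, by
\eqref{close}, the expected total number of deleted points is at most
$4R'\delta M$. Fix the $z_b$ so that this number is $O(\eta)M$.

Place each $B_\alpha$ on the first coordinate axis. With vectors $y_b\in\Z^J$
very far apart, put
$$S=\bigcup_b\,(y_b+A_b'+B_{\alpha_b}),\qquad
\psi=\sum_b\psi_b*1_{y_b+B_{\alpha_b}} .$$
Points of different tiles never differ by $(t,0,\dots,0)$ with $|t|\le R$. The
tiles of type $\alpha$ contain $(p_\alpha+O(\eta))M$ points. Different blocks
have disjoint supports, so
\begin{equation}\label{error}
\|1_S-\psi\|_{l_2}^2=O(\eta)M .
\end{equation}

\textbf{Its Fourier transform.} Let $0<|v|\le1/2$ and
$I=\{\theta+sv:0\le s\le1\}$. Then
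\begin{equation}\label{chirp}
\frac1N\Big|\sum_{0\le x<N}e\Big(x(\theta-\xi)+\frac{vx^2}{2N}\Big)\Big|^2\ \to\
\frac{1_I(\xi)}{|v|}\quad\text{in }L_1(\T).
\end{equation}
Indeed, for $\xi$ inside $I$ the phase has a monotone derivative of modulus at
most $1/2$. The sum thus differs by a bounded quantity from the corresponding
integral \cite[Ch.~V, \S4]{Z}. This is a Fresnel integral of modulus
$(1+o(1))\sqrt{N/|v|}$. So \eqref{chirp} holds pointwise inside $I$. It holds in
$L_1$ because both sides are nonnegative with integral $1$.

Apply \eqref{chirp} in each coordinate to each term $c_ke(k\cdot\theta_b)$ of
$\psi_b$. On the set of points lying only in the box $Q_k$ of a block
$(\alpha,m,\Theta,V)$, we obtain in measure
$$\frac{|\widehat\psi(\xi)|^2}{M}\ \to\
\frac{\|\Psi\|_2^2}{\delta}\,\frac{F_{B_\alpha}(\xi_1)}{v_\alpha(k\Theta)}
=(1+O(\eta))\,\frac{(w(\xi_1)+\eta)\,F_{B_\alpha}(\xi_1)}{F_{B_\alpha}(\xi_1)+\eta}.$$
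The right side is $w(\xi_1)+O(\sqrt\eta)$ wherever all
$F_{B_\alpha}(\xi_1)\ge\sqrt\eta$. The measure of the remaining set tends to
zero with $\eta$, since each $F_{B_\alpha}$ has finitely many zeros.

Together with \eqref{error}, this shows that $F_S(\xi)$ is as close as we wish
to $w(\xi_1)$ in measure, when $\eta$ is small and $M$ is large. Projecting $S$
to $\Z$ by $\pi_q$ with large $q$ gives (a), (b) and (c). The theorem is proved.

\section{Flat almost Sidon sets}

Fix $H\ge0$. A vector of $\Z^d$ is \emph{short} if it has the form
$(t,0,\dots,0)$ with $|t|\le H$. A set is \emph{separated} if none of its nonzero
differences is short. A pair $(b,b')\in B\times B'$ is \emph{ambiguous} if there
is another pair $(c,c')\in B\times B'$ such that $(c-b)-(c'-b')$ is short. Let
$\kappa(B,B')$ be the proportion of ambiguous pairs. These notions are preserved
by $\pi_q$ for large $q$. For example, if $H=0$ and $S$ is Sidon with $|S|\ge2$,
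then $\kappa(S,S)=1/|S|$.

\begin{st}{Theorem 5.1}
Let $A=-A\subset\T$ be measurable, $H\ge0$ and $\eps>0$. There is a finite
separated set $S\subset\Z$, $|S|\ge2$, such that
$$\kappa(S,S)<\eps,\qquad\lambda\{|F_S-1_A|>\eps\}<\eps .$$
\end{st}

The set $S$ will be a union of many pieces whose Fourier transforms are large on
almost disjoint sets, with few ambiguous pairs between different pieces. By
Theorem 4.1 it is enough to find random pieces.

A \emph{random set} $\B$ will always take finitely many values, each finite and
nonempty. We put $w_{\B}=\E F_{\B}$. For two random sets, $\kappa$ denotes the
mean of $\kappa$ over independent samples.

Let $p$ be an odd prime. Divide the $p+1$ directions in $\mathbf F_p^2$ into two
equal classes, labelled $+$ and $-$. Let $\ell_\pm$ be a uniformly random affine
line with direction in the corresponding class. We regard it as a subset of the
square $\{0,\dots,p-1\}^2\subset\Z^2$.

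\begin{st}{Lemma 5.2}
There is an even real trigonometric polynomial $g=g_p$ on $\T^2$ such that
$|g|\le1$, $\int g=0$, $\|g\|_2\to2/3$ as $p\to\infty$, and
$$\|w_{\ell_\pm}-(1\pm g)\|_1\le2/p .$$
\end{st}

Proof. For $u\in\mathbf F_p^2$ let
$\phi_u(\zeta)=p^{-4}\big|\sum_ye(y\cdot(\zeta+u/p))\big|^2$, where $y$ runs
over the square. Then $\sum_u\phi_u=1$ and $\int\phi_u=p^{-2}$. The mean of
$F_\ell$ over the $p$ lines with direction $D$ is
$p\sum_{u\in D^\perp}\phi_u$.

For $u\ne0$ let $\chi(u)=\pm1$ be the label of the direction $u^\perp$, and put
$g=\sum_{u\ne0}\chi(u)\phi_u$. This function is even, $|g|\le1$ and $\int g=0$.
Moreover,
$$w_{\ell_\pm}=p\phi_0+\frac p{p+1}(1-\phi_0\pm g),$$
which gives the $L_1$ estimate.

Let $d\ne0$ and $|d_1|,|d_2|<p$. Exactly one of $w_{\ell_+},w_{\ell_-}$ has a
nonzero Fourier coefficient at $d$, equal to
$\frac2{p+1}(1-|d_1|/p)(1-|d_2|/p)$. Since
$w_{\ell_+}-w_{\ell_-}=\frac{2p}{p+1}g$, we get
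$$\|g\|_2^2\to\Big(\int_{-1}^1(1-|x|)^2dx\Big)^2=\frac49 .$$
The lemma is proved.

\begin{st}{Lemma 5.3}
Let $\B_1,\dots,\B_K$ be random separated subsets of $\Z^d$, let
$a_1,\dots,a_K$ be bounded even real measurable functions on $\T^d$, and let
$\eps>0$. For some $d'$ there are an even function $Z$ on $\T^{d'}$ with
standard normal distribution and random separated sets
$\B_i'\subset\Z^{d+d'}$ such that
$$\Big\|w_{\B_i'}(\xi,\zeta)-w_{\B_i}(\xi)
\exp\Big(a_i(\xi)Z(\zeta)-\tfrac12a_i(\xi)^2\Big)\Big\|_1<\eps$$
and $\kappa(\B_i',\B_{i'}')<\kappa(\B_i,\B_{i'})+\eps$ for all $i,i'$.
\end{st}

Proof. The normal densities with variance $1$ and means $a,a'$ are at
$L_1$-distance at most $|a-a'|$. So we may assume that each $a=a_i$ is a cosine
polynomial. It is then a real linear combination of the functions
$\cos^2(\pi x\cdot\xi)$, $x\in\Z^d$. For every small $t>0$ there is thus a
finitely valued random pair $(s,x)\in\{\pm1\}\times\Z^d$ with
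$$\E\,s\cos^2(\pi x\cdot\xi)=ta(\xi).$$
Any unused probability is divided equally between $(1,0)$ and $(-1,0)$.

Given $(s,x)$, sample a line $\ell_s$. For each of its points $y$ independently,
let $\varphi(y)$ be $0$ or $x$ with equal probabilities. Put
$\mathbf C=\{(\varphi(y),y):y\in\ell_s\}\subset\Z^d\times\Z^2$. Then
$$w_{\mathbf C}(\xi,\zeta)
=1+\E\big[\cos^2(\pi x\cdot\xi)\,(w_{\ell_s}(\zeta)-1)\big].$$
For each $\xi$ this function of $\zeta$ has integral $1$. By Lemma 5.2 it is
within $2/p$ of $1+ta(\xi)g(\zeta)$ in $L_1(\T^2)$.

Take a large $L$, a prime $p>L^2$ and $t=1/(\sqrt L\,\|g\|_2)$. Let
$\mathbf C_1,\dots,\mathbf C_L$ be copies of $\mathbf C$, independent of each
other and of $\B_i$, each using its own factor $\Z^2$ in
$\Z^d\times(\Z^2)^L$. Put
$$\B_i'=\B_i+\mathbf C_1+\dots+\mathbf C_L .$$
The new coordinates of a point determine its summands in the $\mathbf C_l$. So
the sum is direct and $\B_i'$ is separated. Also $w_{\B_i'}$ is within $2L/p$,
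in $L_1$, of
$$w_{\B_i}(\xi)\prod_{l\le L}\big(1+ta_i(\xi)g(\zeta_l)\big).$$

Put $Z_L=t\sum_lg(\zeta_l)$. By the law of large numbers, the logarithm of the
product over $l$ is $a_iZ_L-a_i^2/2+o(1)$ in measure as $L\to\infty$. The law of
$Z_L$ is continuous, and it tends to the standard normal law by the central
limit theorem. Let $Z$ be the nondecreasing function of $Z_L$ that is exactly
standard normal. It is even, and $Z-Z_L\to0$ in measure. The products and the
exponentials are bounded in $L_2$, so their difference tends to zero in $L_1$.

It remains to estimate $\kappa$. Sample $\B_i'$ and $\B_{i'}'$ independently.
With probability at least $1-2L/p$, their $l$th lines have different directions
for every $l$. Suppose this happens and $(c-b)-(c'-b')$ is short. In each factor
$\Z^2$, the vectors $c-b$ and $c'-b'$ have the same component. This component
lies in $(-p,p)^2$ and belongs to both directions modulo $p$, so it is zero.
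Thus $b,c$ have the same summands in the $\mathbf C_l$, and so do $b',c'$. A
pair can therefore be ambiguous only if its part in $\B_i\times\B_{i'}$ is
ambiguous. Hence $\kappa$ increases by at most $2L/p$. The lemma is proved.

\medskip
\textbf{Proof of Theorem 5.1.} Fix an integer $K>\max(2,4/\eps)$ and a small
$\eta>0$.

\textbf{Random pieces.} Partition $\R$ into intervals $I_1,\dots,I_K$ of
standard Gaussian measure $1/K$. Approximate $K1_{I_i}$, in $L_1$ of this
measure, by a smooth positive function $f_i$ that has mean $1$ and is constant
near each of $\pm\infty$.

Let $W$ be Brownian motion, and put
$b_i(t,x)=\partial_x\log\E f_i(x+W_{1-t})$. This function is bounded and
continuous on $[0,1]\times\R$. It\^o's formula gives
$$f_i(W_1)=\exp\Big(\int_0^1b_i(t,W_t)\,dW_t-\frac12\int_0^1b_i(t,W_t)^2dt\Big).$$
Replace both integrals by left Riemann sums. For large $N$ and independent
standard normal $Z_1,\dots,Z_N$, the variable $f_i((Z_1+\dots+Z_N)/\sqrt N)$ is
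then arbitrarily close in probability to
$$\prod_{s=1}^N\exp\big(a_{i,s}Z_s-\tfrac12a_{i,s}^2\big),\qquad
a_{i,s}=\frac1{\sqrt N}\,b_i\Big(\frac{s-1}N,\frac{Z_1+\dots+Z_{s-1}}{\sqrt N}\Big).$$

Start from $\B_i=\{0\}\subset\Z$ and apply Lemma 5.3 successively with
$a_{i,1},\dots,a_{i,N}$. Each application supplies the next $Z_s$ as an even
function of new coordinates. So the $Z_s$ are independent and the $a_{i,s}$ are
even. The $L_1$ errors at most add, since each new factor has mean $1$ in the
new coordinates.

Apply the lemma once more, with all $a_i=c\,1_{\T\setminus A}(\xi_1)$ and $c$
large. The corresponding factor is close in measure to $1_A(\xi_1)$. Then
project to $\Z$, using \eqref{proj}. We obtain random separated sets
$\B_1,\dots,\B_K\subset\Z$ with $\kappa(\B_i,\B_{i'})<\eta$ and the following
property:

\medskip\noindent
$(*)$ outside a set of measure $\eta$, one of the numbers $w_{\B_i}(\xi)$ is
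within $\eta$ of $K1_A(\xi)$, and all the others are less than $\eta$.

\medskip
\textbf{Assembling the set.} Let $D$ bound the diameters of all values of all
the $\B_i$. We shall apply Theorem 4.1 to each $w_{\B_i}$ with a common large
$M$, and we need the tiles of different pieces not to interact. For this we use
the sets of its proof before their projection to $\Z$.

Take $R=D+H$ and accuracy $\eta$. Place the resulting sets
$S_i\subset\Z\times\Z^{J_i-1}$ in the lattice $\Z\times\prod_i\Z^{J_i-1}$, so
that they share only the first coordinate. To keep $F_{S_i}$ while separating
the tiles, we use the following choice of parameters.

In that proof the cubes have side $N_b=O(M^{1/J_i})$, with constants that may
now depend on the fixed blocks. Two tiles of $S_i$ may lie on one line parallel
to the first axis, and we must exclude this. So we identify the first coordinate
of $\Z^{J_i}$ with the common axis only modulo a large integer, as follows.

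Let $P>10(D+H+1)$ be an integer. We need a set $S_i$ satisfying (b) and (c) of
Theorem 4.1 in which \emph{each line parallel to the first axis contains at most
one tile}. To obtain it, repeat the proof of Theorem 4.1 with an additional
coordinate $x_0\in\{0,\dots,P-1\}$, which now plays the role of the first axis,
as described in Lemma 5.4 below.

\begin{st}{Lemma 5.4}
Given $w=\sum p_\alpha F_{B_\alpha}$ and $R,\eps>0$, let $S\subset\Z$ be a set
provided by Theorem 4.1. For every sufficiently large $M'$ there is a set
$G\subset\Z$ such that $S\times G\subset\Z^2$ has between $(1-\eps)M'$ and
$(1+\eps)M'$ points, and $F_{S\times G}(\xi,\zeta)$ is within $\eps$ of
$F_S(\xi)$ outside a set of measure $\eps$.
\end{st}
```The draft above breaks off at a faulty paragraph ("Assembling the set") and should be discarded. The complete paper, with that step corrected, follows.

```latex
\documentclass{article}
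\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\Z{\mathbf Z}
\def\T{\mathbf T}
\def\R{\mathbf R}
\def\E{\mathsf E}
\def\Prob{\mathsf P}
\def\K{\mathcal K}
\def\B{\mathbf B}
\def\eps{\varepsilon}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\diam}{diam}
\newenvironment{st}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}

\begin{document}
\title{Flat polynomials, the spectrum of Sidon automorphisms
and tensor roots of the planar shift}
\author{}
\maketitle

\begin{abstract}
Every Sidon automorphism is shown to have singular spectrum without the group
property. No condition on the growth of its parameters is needed, and the
spectral types of all its tensor powers are determined. The Sidon condition
cannot be replaced by dissipativity of the square: we construct a continuum of
spectrally non-isomorphic rank-one automorphisms with simple absolutely
continuous spectra, all of whose pairwise products are isomorphic to the planar
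shift. One of them has simple Lebesgue spectrum.

Bibliography: 15 titles.
\end{abstract}

\section{Introduction}

\textbf{Flat polynomials.} Let $\T=\R/\Z$ and $e(t)=e^{2\pi it}$, and let
$\lambda$ denote the Haar probability measure on a torus. For a finite nonempty
set $S\subset\Z^d$ put
$$F_S(\xi)=\frac1{|S|}\Big|\sum_{s\in S}e(s\cdot\xi)\Big|^2,\qquad \xi\in\T^d .$$
A sequence of sets $S_j\subset\Z$, $|S_j|\ge2$, is \emph{flat} if $F_{S_j}\to1$
in measure, or equivalently in $L_1$. The spectral measure of a rank-one
automorphism is an infinite product of such functions, which led Bourgain
\cite{B} to ask whether flat sequences exist. A set is \emph{Sidon} if its
nonzero differences are all distinct. This paper rests on two facts. Sidon sets
are never flat (Lemma 3.1), but sets in which almost all differences are
distinct can be flat (Theorem 5.1).

\medskip
\textbf{The spectrum of Sidon automorphisms.} Ryzhikov \cite{R24} proved
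singularity of the spectrum for \emph{simple} Sidon automorphisms, in which each
spacer is much larger than the preceding one; see also \cite{DE}. In \cite{R26}
he determined which tensor powers are singular for a subclass of these, where
the numbers of columns $r_j$ are constant on blocks of prescribed length. For a
general rank-one automorphism singularity is known when $\sum r_j^{-2}=\infty$
\cite{KR}. Theorem 3.2 removes all such restrictions in the Sidon class.

\emph{The spectral type $\sigma$ of every Sidon automorphism is singular, and
$\sigma\perp\sigma*\sigma$. The power $\sigma^{*n}$ is singular if
$\sum r_j^{2-2n}=\infty$ and is equivalent to $\lambda$ otherwise.}

\medskip
\textbf{Roots of the planar shift with absolutely continuous spectrum.} By the
planar shift we mean a nonzero translation of $\R^2$ with Lebesgue measure. The
main theorem of \cite{R24} gives a continuum of spectrally different rank-one
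automorphisms whose pairwise products are isomorphic to this shift. All of them
have singular spectrum, and one might expect the same of every rank-one
automorphism with dissipative square. Theorem 6.1 shows that this is false.

\emph{There are rank-one automorphisms $T_t$, $0<t\le1$, of an infinite measure
space such that all $T_s\times T_t$ are isomorphic to the planar shift, and the
spectral type of $T_t$ is the restriction of $\lambda$ to a set of measure $t$.}

\medskip
\textbf{The Banach problem.} The automorphism $T_1$ is ergodic and conservative
and has simple Lebesgue spectrum. It solves the Banach problem for infinite
measure (see the discussion in \cite{Rt}), and does so in rank one. For a
probability space a smooth example is given in \cite{O1}; for flows see
\cite{Pr}. The automorphisms $T_t$, $t<1$, answer the question in \cite{R26}
whether a spectrum can be absolutely continuous without being Lebesgue.

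The preprint \cite{A} claims a conservative example with simple Lebesgue
spectrum, based on the flatness of Singer sets. These sets are Sidon, so
Lemma 3.1 rules out their flatness. The $L_1$-norms associated with dense Sidon
sets are also studied by Sanders \cite{S}.

\medskip
\textbf{Sources of the methods.} Section 4 follows the scheme of OpenAI's
construction of ultraflat polynomials with coefficients $\pm1$ \cite{O2}:
quadratic phases are substituted into a function with nonparallel frequencies,
the volumes of the resulting frequency boxes are prescribed, and the boxes are
packed. We adapt this scheme to coefficients $0,1$ and to a nonconstant modulus.
It gives no control of repeated differences. That control comes in \S5 from
lines over finite fields and a martingale representation. The dummy stages in
\S6 are taken from \cite{R24}.

\section{Auxiliary statements. Rank-one constructions}

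A rank-one construction is given by heights $h_j$ and finite sets
$S_j\subset\Z$ with $\min S_j=0$, gaps at least $h_j$, and
$\max S_j+h_j\le h_{j+1}$. The tower $X_j$ consists of disjoint intervals
$T^lE_j$, $0\le l<h_j$, called levels, and
$$E_j=\bigsqcup_{s\in S_j}T^sE_{j+1}.$$
The set $\bigsqcup_{0\le l<h_j}T^{s+l}E_{j+1}$ is the \emph{column} $s$ of $X_j$.
We write $r_j=|S_j|$ and $F_j=F_{S_j}$, and assume $r_j\ge2$ until \S6. The
automorphism $T$ preserves Lebesgue measure $\mu$ on $X=\bigcup X_j$.

We use the following standard facts (see \cite{B,CN,KR}). The automorphism $T$
is ergodic. The cyclic spaces of the functions $1_{E_j}$ increase to
$L_2(\mu)$, so its spectrum is simple. The normalized spectral measures
$\sigma_j$ of these functions satisfy
\begin{equation}\label{riesz}
\sigma_j=F_j\,\sigma_{j+1}=\lim_{N\to\infty}F_jF_{j+1}\cdots F_N\,\lambda
\quad\text{(weak limit)},
\end{equation}
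and any product of the $F_i$ over finitely many distinct indices has
integral $1$. Thus $T$ has spectral type $\sigma=\sum2^{-j}\sigma_j$. Since
$\sigma_j\ll\sigma_{j+1}$, the type $\sigma^{*n}$ of $T^{\otimes n}$ is
equivalent to $\sum_{j\ge j_0}2^{-j}\sigma_j^{*n}$ for any $j_0$.

As in \cite{R24}, the construction is \emph{Sidon} if, for all $j\ge j_0$ and
$h_j<m\le h_{j+1}$, the set $T^mX_j$ meets at most one column of $X_j$. We may
assume $h_{j_0}\ge2$. Put $D_j=\{a-b:\ a,b\in S_j,\ a\ne b\}$.

\begin{st}{Lemma 2.1}
For a Sidon construction the following hold.

{\rm(a)} For $j\ge j_0$, the $r_j(r_j-1)$ differences forming $D_j$, together
with $0$, lie at mutual distances at least $h_j$.

{\rm(b)} An integer has at most one representation as a finite sum
$\sum_{j\ge j_0}d_j$ with $d_j\in D_j\cup\{0\}$.
\end{st}

Proof. Let $a,b,a',b'\in S_j$ and $0<a-b\le a'-b'\le a-b+2h_j-2$. The number
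$m=a-b+h_j-1$ lies in $(h_j,h_{j+1}]$, and $T^mX_j$ meets both columns $a$ and
$a'$. Hence $a=a'$. It follows that the differences are distinct and that
\begin{equation}\label{near}
x,y\in D_j\cup\{0\},\quad 0<x-y\le2h_j-2\quad\Longrightarrow\quad x-y\in D_j .
\end{equation}
Elements of $D_j$ have modulus at least $h_j$, so (a) follows.

Suppose two representations of an integer differ, and let $j+1$ be the last
index at which they do. Clearly $j\ge j_0$. By \eqref{near} some positive
$d\in D_{j+1}$ has the form
$$d=(u-v)+(u'-v'),\qquad u,v,u',v'\in S_{j_0}+\dots+S_j .$$
The levels of $X_{j+1}$ numbered $u,v,u',v'$ lie in $X_j$. We may assume that
$m=u-v\ge d/2$.

The map $T^d$ carries one column of $X_{j+1}$ onto another. If
$d<h_{j+1}+h_j$, then $T^{h_{j+1}}X_j$ would therefore meet every column of
$X_j$. So $d\ge h_{j+1}+h_j$, and $h_j<m<h_{j+1}$. Now $T^m$ carries level $v$
onto level $u$, and a part of level $u'$ into level $v'$. Hence the levels $u$
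and $v'$ lie in one column of $X_j$. This gives
$d=(u-v')+(u'-v)<h_j+h_{j+1}$, a contradiction. The lemma is proved.

\medskip
By \eqref{riesz} and (b), for $j\ge j_0$ we have
\begin{equation}\label{coef}
\widehat\sigma_j\Big(\sum_{i\ge j}d_i\Big)=\prod_{i:\,d_i\ne0}r_i^{-1},
\qquad d_i\in D_i\cup\{0\},
\end{equation}
and all other Fourier coefficients of $\sigma_j$ vanish. The next lemma is the
argument that Peyri\`ere \cite{P} used for classical Riesz products.

\begin{st}{Lemma 2.2}
Let real functions $Y_i$ be uncorrelated with respect to each of two probability
measures. Suppose that both variances of $Y_i$ are at most $V_i$, and let
$\Delta_i$ be the difference of its two means. If $\sum\Delta_i^2/V_i=\infty$,
then the measures are mutually singular.
\end{st}

Proof. The two means of $\sum_{i\le N}\Delta_iY_i/V_i$ differ by
$K_N=\sum_{i\le N}\Delta_i^2/V_i$, and both variances are at most $K_N$. Apply
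Chebyshev's inequality and let $N\to\infty$.

\medskip
\textbf{Projection to $\Z$.} Put $\pi_q(x)=x_1+qx_2+\dots+q^{d-1}x_d$. For
large $q$ this map is injective on any given finite set $S\subset\Z^d$, and then
$F_{\pi_qS}(\xi)=F_S(\xi,q\xi,\dots,q^{d-1}\xi)$. For measurable $A\subset\T$
and continuous $\varphi$,
\begin{equation}\label{proj}
\int_A\varphi(\xi,q\xi,\dots,q^{d-1}\xi)\,d\xi\ \to\
\int_{A\times\T^{d-1}}\varphi\,d\lambda,\qquad q\to\infty .
\end{equation}
For characters this is the Riemann--Lebesgue lemma, and the general case follows
by uniform approximation. Hence approximations in measure involving finitely
many functions $F_S$ and the function $1_A(\xi_1)$ survive the projection when
$q$ is large.

\section{Singularity of the spectrum of Sidon automorphisms}

A Sidon set in a finite group can be flat; Singer sets are an example. The proof
that this cannot happen in $\Z$ uses the connectedness of the circle.

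\begin{st}{Lemma 3.1}
Let sets $S_j\subset\Z$, $|S_j|\ge2$, have property {\rm(a)} of Lemma 2.1 with
$h_j\to\infty$, and let $\Omega_j=\{|F_{S_j}-1|>1/50\}$. Then for every
nonnegative $q\in L_1(\T)$
$$\liminf_{j\to\infty}\int_{\Omega_j}q\,d\lambda\ \ge\ \frac1{26}\int q\,d\lambda .$$
In particular, $\lambda\{|F_S-1|>1/50\}\ge1/26$ for every finite Sidon set
$S\subset\Z$ with $|S|\ge2$.
\end{st}

Proof. The last assertion follows from the first by taking $S_j=jS$ and $q=1$.
For the first we may assume that $q$ is a trigonometric polynomial and that
$\nu=q\lambda$ is a probability measure. Let $h_j>\deg q$, and drop the index
$j$. The functions $1$ and $e((s-t)\xi)$, where $s,t\in S$ and $s\ne t$, are
orthonormal in $L_2(\nu)$.

We have $F(0)=r\ge2$, while $F_j\lambda\to\lambda$ weakly. By continuity there
are points $\zeta=\zeta_j\to0$ with $F(\zeta)=4r/5$. Choose $|\omega|=1$ such
that $\omega\sum_se(s\zeta)=2r/\sqrt5$, and put
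$$f(\xi)=r^{-1/2}\sum_{s\in S}e(s\xi),\qquad
g(\xi)=\sqrt5\,\omega f(\xi+\zeta)-2f(\xi)=\sum_{s\in S}b_se(s\xi).$$
Then $\sum b_s=0$ and $\sum|b_s|^2=1$. Orthonormality gives
$$\int|g|^2d\nu=1,\qquad\int(|g|^2-1)^2d\nu\le1,$$
$$\int(\operatorname{Im}\bar fg)^2d\nu
=\frac1{4r}\sum_{s\ne t}|b_s-\bar b_t|^2\le\frac12 .$$

Let $G$ be the complement of $\Omega\cup(\Omega-\zeta)$. The identity
$$4\operatorname{Re}\bar fg=5\big(F(\xi+\zeta)-1\big)-4\big(F(\xi)-1\big)+1-|g|^2$$
shows that the norm of $\operatorname{Re}\bar fg$ in $L_2(G,\nu)$ is at most
$(9/50+1)/4<0.3$. Therefore
$$0.98\int_G|g|^2d\nu\le\int_G|\bar fg|^2d\nu\le0.59,\qquad
\int_{\T\setminus G}|g|^2d\nu\ge\frac{39}{98}.$$
Since $\int|g|^4d\nu\le2$, the Cauchy--Schwarz inequality yields
$\nu(\T\setminus G)\ge\frac12(39/98)^2>1/13$. Finally,
$\nu(\Omega-\zeta)-\nu(\Omega)\to0$ because $\zeta\to0$. The lemma is proved.

\begin{st}{Theorem 3.2}
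Let $\sigma$ be the spectral type of a Sidon automorphism, and let $n\ge1$. If
$\sum_jr_j^{2-2n}<\infty$, then $\sigma^{*n}$ is equivalent to $\lambda$. If
$\sum_jr_j^{2-2n}=\infty$, then $\sigma^{*n}\perp\lambda$ and
$\sigma^{*n}\perp\sigma^{*m}$ for all $m>n$. In particular, $\sigma$ is always
singular and $\sigma\perp\sigma*\sigma$.
\end{st}

Proof. Fix $j\ge j_0$.

\textbf{Singularity of $\sigma$.} We show that an absolutely continuous part
would force local flatness (compare \cite{B,AN}). Let $\rho$ be the density of
the absolutely continuous part of $\sigma_j$, and put $q=\min(\rho,1)$. For a
finite set $I$ of indices $i\ge j$ put $\Pi_I=\prod_{i\in I}F_i$. By
\eqref{riesz}, $\sigma_j=\Pi_I\nu_I$, where the probability measure $\nu_I$ is a
weak limit of products of the remaining factors. Hence
$\int\rho/\Pi_I\,d\lambda\le1$. As $x^2\le e^x+e^{-x}$, we get
$$\int q\Big(\sum_{i\in I}\log F_i\Big)^2d\lambda
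\le\int q\,(\Pi_I+1/\Pi_I)\,d\lambda\le2 .$$
The average of $(\sum_{i\in I}x_i)^2$ over all $I\subset\{j,\dots,N\}$ is at
least $\frac14\sum x_i^2$. So $\sum_i\int q\log^2F_i\,d\lambda\le8$, and
therefore $\int_{\Omega_i}q\,d\lambda\to0$. By Lemma 3.1, $q=0$.

\textbf{The convergent case.} The following computation appears in \cite{R26}.
By \eqref{coef},
$$\sum_{x\in\Z}\widehat\sigma_j(x)^{2n}
=\prod_{i\ge j}\big(1+(r_i^2-r_i)r_i^{-2n}\big).$$
The product is finite and tends to $1$ as $j\to\infty$. So the measures
$\sigma_j^{*n}$ have densities tending to $1$ in $L_2$, and
$\sigma^{*n}\sim\lambda$.

\textbf{The divergent case.} Let $n<m\le\infty$, where $\sigma_j^{*\infty}$
means $\lambda$. By \eqref{coef}, the functions
$$Y_i=F_i-1=r_i^{-1}\sum_{d\in D_i}e(d\xi),\qquad i\ge j,$$
are uncorrelated with respect to both $\sigma_j^{*n}$ and $\sigma_j^{*m}$.
Their means differ by
$$\Delta_i=(r_i-1)(r_i^{-n}-r_i^{-m})\ge r_i^{1-n}/4 .$$
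If $d\ne d'$ belong to $D_i$, then by Lemma 2.1(b) any representation of $d-d'$
has a nonzero $i$th term. Thus $\widehat\sigma_j(d-d')\le1/r_i$, and both
variances of $Y_i$ are at most $V_i=1+r_i^{2-n}$.

Lemma 2.2 now gives $\sigma_j^{*n}\perp\sigma_j^{*m}$ when $n\ge2$, and also
when $n=1$ and $\sum1/r_i=\infty$. In the remaining case $n=1$ and
$\sum1/r_i<\infty$. Then $\sigma^{*m}\sim\lambda$ for all $m\ge2$, and we
already know that $\sigma\perp\lambda$. The theorem is proved.

\medskip
\textbf{Remark.} The Gaussian automorphism and the Poisson suspension over $T$
have reduced spectral type $\sum_{n\ge1}\sigma^{*n}/n!$. Over a Sidon
automorphism they therefore have singular spectrum exactly when
$\sum_jr_j^{-n}=\infty$ for every $n$.

\section{Realization of averaged polynomials}

We show that any average of functions $F_B$ can be approximated by a single
function $F_S$, with $S$ assembled from distant copies of the sets $B$.

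\begin{st}{Theorem 4.1}
Let $w=\sum_\alpha p_\alpha F_{B_\alpha}$ be a finite convex combination with
$p_\alpha>0$ and $B_\alpha\subset\Z$, and let $R,\eps>0$. For every
sufficiently large real $M$ there is a set $S\subset\Z$ with the following
properties.

{\rm(a)} $S$ is a union of translates of the sets $B_\alpha$, called tiles,
lying at mutual distances greater than $R$.

{\rm(b)} The tiles of type $\alpha$ together contain between
$(1-\eps)p_\alpha M$ and $(1+\eps)p_\alpha M$ points.

{\rm(c)} $|F_S-w|<\eps$ outside a set of measure less than $\eps$.
\end{st}

The proof needs two lemmas.

\begin{st}{Lemma 4.2}
For $0<\eta<1$ there are $n\ge2$ and a Riemann integrable function
$\Phi:\T^n\to\{0,1\}$ with mean $\delta\in(0,\eta)$ such that
$\|\Phi-\Psi\|_2^2\le\eta\delta$. Here $\Psi$ is the part of the Fourier series
of $\Phi$ with frequencies in $\{0,\pm1\}^n\setminus\{0\}$.
\end{st}

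Proof. Let $Y_n=\sqrt{2/n}\sum_{i\le n}\cos2\pi t_i$, and let $\Phi$ be the
indicator of $\{Y_n>c\}$, where a standard normal variable exceeds $c$ with
probability $\eta/2$. Then $\delta\to\eta/2$ as $n\to\infty$. The zero frequency
contributes $\delta^2$ to $\|\Phi-\Psi\|_2^2$. So it suffices to show that the
contribution of the frequencies outside $\{0,\pm1\}^n$ tends to zero.

If $\varphi''$ is bounded, then $\varphi(Y_n)$, as a function of $t_i$, is
within $O(1/n)$ of an affine function of $\cos2\pi t_i$. Its frequencies with
$|k_i|\ge2$ thus contribute $O(n^{-2})$ for each $i$, and $O(1/n)$ in total. By
the central limit theorem, $\limsup_n\|\Phi-\varphi(Y_n)\|_2$ is arbitrarily
small for a suitable bounded $\varphi$ of this kind. The lemma is proved.

\medskip
\textbf{Blocks and boxes.} Let $\K=-\K\subset\{0,\pm1\}^n\setminus\{0\}$ consist
of $2J$ row vectors. Two of them are parallel only if they are equal or
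opposite. Fix numbers $\gamma_k=\gamma_{-k}>0$ with $\sum_{k\in\K}\gamma_k=1$,
and smooth positive even functions $v_\alpha$ on $\T^J$ with
$\sum p_\alpha v_\alpha=1$.

A \emph{block} consists of a type $\alpha$, a mass $m>0$ and matrices
$\Theta\in\T^{n\times J}$, $V\in\R^{n\times J}$ such that each of the
\emph{boxes}
$$Q_k=k\Theta+\big\{(s_1(kV)_1,\dots,s_J(kV)_J):\ 0\le s_j\le1\big\}\subset\T^J,
\qquad k\in\K,$$
has volume $\prod_j|(kV)_j|=m\gamma_kv_\alpha(k\Theta)$. Note that
$Q_{-k}=-Q_k$.

\begin{st}{Lemma 4.3}
There is a sequence of finite families of blocks
$(\alpha_b,m_b,\Theta_b,V_b)$ such that

{\rm(i)} $\max_b\|V_b\|\to0$, and the entries of each $\Theta_b$ together with
$1$ are rationally independent;

{\rm(ii)} $\sum_bm_b\varphi(\alpha_b,\Theta_b)\to
\sum_\alpha p_\alpha\int\varphi(\alpha,\Theta)\,d\Theta$ for every continuous
$\varphi$;

{\rm(iii)} the measure of the set of points lying in exactly one box tends
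to $1$.
\end{st}

Proof. \textbf{Prescribing the volumes.} This step uses the device of
\cite[\S4]{O2}. Write $\K=\{\pm k_1,\dots,\pm k_J\}$. Choose $y_j\in\R^n$
orthogonal to $k_j$ and to no other $k_i$. The map
$$(s_1,\dots,s_J)\mapsto\Big(\prod_{j\le J}k_i\cdot(y_j+s_jk_j)\Big)_{i\le J}$$
vanishes at $0$ and has an invertible diagonal derivative there. By the inverse
function theorem and homogeneity, there is a smooth matrix function
$V(\alpha,\Theta)$ with
$\prod_j|(kV(\alpha,\Theta))_j|=\gamma_kv_\alpha(k\Theta)$ for all $k\in\K$.
Thus every triple $\alpha,m,\Theta$ defines a block, with
$V=m^{1/J}V(\alpha,\Theta)$.

\textbf{Random packing.} We use a version of R\"odl's method \cite{Ro}. Fix
$\tau>0$ and an integer $L$. Put $u_i=\exp(-i\tau)$ and $U_0=\T^J$. In round
$i=1,\dots,L$ take the blocks of mass $m_i$ given by a Poisson process of pairs
$(\alpha,\Theta)$ with intensity
$$\frac{\tau p_\alpha}{m_i\,u_{i-1}^{J-1}}\
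\prod_{j\le J}1_{U_{i-1}}(k_j\Theta)\ d\Theta .$$
Remove their boxes from $U_{i-1}$ to obtain the symmetric set $U_i$. If the
masses are small, a fixed point almost surely lies on no face of a box, since
the equation of a face has nonzero gradient in $\Theta$.

The masses range over reciprocals of integers. We write $\Lim x=x_0$ if
$$\limsup_{m_1\to0}\ \cdots\ \limsup_{m_L\to0}|x-x_0|=0 .$$
By Fatou's lemma, bounded convergence holds for such limits. Call points
$\xi_1,\dots,\xi_q\in\T^J$ \emph{generic} if they have infinite order and
$\xi_a\ne\pm\xi_{a'}$ for $a\ne a'$. We claim that for all generic points
\begin{equation}\label{nibble}
\Lim\Prob(\xi_1,\dots,\xi_q\in U_i)=u_i^q .
\end{equation}

This is clear for $i=0$. Assume it for $i-1$, write $u=u_{i-1}$, and condition
on $U=U_{i-1}$. Let $\xi\notin\partial U$. As $m_i\to0$, the expected number of
boxes of round $i$ that contain $\xi$ tends to
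$$\Lambda(\xi)=\tau u^{1-J}\,1_U(\xi)\sum_{k\in\K}\gamma_k\Gamma_k(\xi).$$
Here $\Gamma_k(\xi)$ is the probability that $l\Theta\in U$ for all
$l\in\K\setminus\{\pm k\}$, when $\Theta$ is uniform on the fibre
$k\Theta=\xi$. To see this, take $k\Theta$ and $n-1$ rows of $\Theta$ as
coordinates, substitute $k\Theta=\xi-m_i^{1/J}y$, and use
$\sum p_\alpha v_\alpha(\xi)=1$. Dominated convergence applies because each
$l\Theta$ is uniform on $\T^J$ along the fibre, and $\partial U$ is null.

For $l\ne\pm k$ the pair $(k\Theta,l\Theta)$ is uniform on $\T^J\times\T^J$.
Hence the expected number of blocks having two incidences between their boxes
and the generic points $\xi_a$ is $O(m_i)$. The numbers of boxes containing
$\xi_1,\dots,\xi_q$ therefore converge to independent Poisson variables with
means $\Lambda(\xi_a)$.

Let $\xi$ have infinite order. On the fibre $k\Theta=\xi$, the $J-1$ points
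$k_j\Theta$ with $k_j\ne\pm k$ are almost surely generic. Indeed, for $j\ne j'$
the point $(k_j\pm k_{j'})\Theta$ is either uniform or a nonzero multiple of
$\xi$. The $2J-2$ points given by two independent matrices on the fibre are also
almost surely generic. By the induction hypothesis,
$$\Lim\E\,\Gamma_k(\xi)=u^{J-1},\qquad\Lim\E\,\Gamma_k(\xi)^2=u^{2J-2}.$$
So $\Lim\E|\Lambda(\xi)-\tau1_U(\xi)|=0$, and \eqref{nibble} follows.

The same argument shows that, with limiting probability $u_{i-1}\tau e^{-\tau}$,
the point $\xi$ lies in $U_{i-1}$ and in exactly one box of round $i$. It is
covered again in a later round with limiting probability $0$, since $\Lambda$
vanishes at points already removed. So the expected measure in (iii) has limit
$$\beta e^{-\tau},\qquad\text{where }\beta=\tau(u_0+\dots+u_{L-1}).$$

Given $U$, the contribution of round $i$ to the sum in (ii) has variance
$O(m_i)$ and mean
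$$\tau u^{1-J}\sum_\alpha p_\alpha\int\varphi(\alpha,\Theta)
\prod_j1_U(k_j\Theta)\,d\Theta .$$
The limits of the first two moments of this mean are again given by
\eqref{nibble}. They show that the whole sum converges in probability to
$\beta\sum p_\alpha\int\varphi\,d\Theta$. Finally, $\beta\to1$ as $\tau\to0$
and $\tau L\to\infty$. Choosing suitable realizations proves the lemma.

\medskip
\textbf{Proof of Theorem 4.1.} Fix an integer
$R'>R+2\max\{|x|:x\in\bigcup B_\alpha\}$ and a small $\eta>0$. Constants in
$O(\cdot)$ below depend only on $B_\alpha$, $p_\alpha$ and $R'$. Take $\Phi$ and
$\Psi=\sum_{k\in\K}c_ke(k\cdot t)$ from Lemma 4.2, keeping only the terms with
$c_k\ne0$. Put
$$\gamma_k=\frac{|c_k|^2}{\|\Psi\|_2^2},\qquad
v_\alpha(\xi)=\frac{F_{B_\alpha}(\xi_1)+\eta}{w(\xi_1)+\eta},\qquad
C(y)=\int\Phi(z)\Phi(z+y)\,dz,$$
where $\xi_1$ now denotes the first coordinate of $\xi\in\T^J$. The function $C$
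is continuous and has mean $\delta^2$. Write $\Theta^j,V^j$ for the columns of
$\Theta,V$. By Lemma 4.3 we can fix a family of blocks such that
\begin{itemize}
\item the total mass of type $\alpha$ is within $\eta$ of $p_\alpha$;
\item the points lying in exactly one box have measure at least $1-\eta$;
\item all sides of boxes are at most $1/2$, and
$|v_\alpha(\xi)/v_\alpha(k\Theta)-1|\le\eta$ on each $Q_k$;
\item for integers $0<|t|\le R'$,
\begin{equation}\label{close}
\sum_bm_b\max\big\{C(t\Theta_b^1+y):\ |y|\le2R'|V_b^1|\big\}\le2\delta^2 .
\end{equation}
\end{itemize}

\textbf{The set $S$.} Now let $M\to\infty$. For a block
$b=(\alpha,m,\Theta,V)$ let $N$ be the integer part of
$\big(mM/(\delta|B_\alpha|)\big)^{1/J}$. On the cube $\{0,\dots,N-1\}^J$ define
$$\theta_b(x)=z_b+\sum_{j\le J}\Big(x_j\Theta^j+\frac{x_j^2}{2N}V^j\Big),\qquad
A_b=\{x:\Phi(\theta_b(x))=1\},\qquad\psi_b=\Psi\circ\theta_b,$$
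where $z_b\in\T^n$ is still to be chosen. Put $\psi_b=0$ outside the cube.

The points $\theta_b(x)$ become equidistributed in $\T^n$, uniformly in $z_b$.
Indeed, for nonzero $k\in\Z^n$ the Weyl sum over $x_1$ is $o(N)$. This follows
from (i) if $kV^1=0$, and from van der Corput's second derivative estimate
\cite[Ch.~V, \S4]{Z} otherwise. Hence
$$|A_b|=(1+o(1))\,\delta N^J,\qquad
\|1_{A_b}-\psi_b\|_{l_2}^2\le(\eta+o(1))\,\delta N^J .$$

Delete from $A_b$ every $x$ such that $x+(t,0,\dots,0)\in A_b$ for some
$0<|t|\le R'$, and call the remaining set $A_b'$. For uniformly random $z_b$, by
\eqref{close}, the expected total number of deleted points is at most
$4R'\delta M$. Fix the $z_b$ so that this number is $O(\eta)M$.

Place each $B_\alpha$ on the first coordinate axis. With vectors $y_b\in\Z^J$
very far apart, put
$$S=\bigcup_b\,(y_b+A_b'+B_{\alpha_b}),\qquad
\psi=\sum_b\psi_b*1_{y_b+B_{\alpha_b}} .$$
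Points of different tiles never differ by $(t,0,\dots,0)$ with $|t|\le R$. The
tiles of type $\alpha$ contain $(p_\alpha+O(\eta))M$ points. Different blocks
have disjoint supports, so
\begin{equation}\label{error}
\|1_S-\psi\|_{l_2}^2=O(\eta)M .
\end{equation}

\textbf{Its Fourier transform.} Let $0<|v|\le1/2$ and
$I=\{\theta+sv:0\le s\le1\}$. Then
\begin{equation}\label{chirp}
\frac1N\Big|\sum_{0\le x<N}e\Big(x(\theta-\xi)+\frac{vx^2}{2N}\Big)\Big|^2\ \to\
\frac{1_I(\xi)}{|v|}\quad\text{in }L_1(\T).
\end{equation}
Indeed, for $\xi$ inside $I$ the phase has a monotone derivative of modulus at
most $1/2$. The sum thus differs by a bounded quantity from the corresponding
integral \cite[Ch.~V, \S4]{Z}. This is a Fresnel integral of modulus
$(1+o(1))\sqrt{N/|v|}$. So \eqref{chirp} holds pointwise inside $I$. It holds in
$L_1$ because both sides are nonnegative with integral $1$.

Apply \eqref{chirp} in each coordinate to each term $c_ke(k\cdot\theta_b)$ of
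$\psi_b$. On the set of points lying only in the box $Q_k$ of a block
$(\alpha,m,\Theta,V)$, we obtain in measure
$$\frac{|\widehat\psi(\xi)|^2}{M}\ \to\
\frac{\|\Psi\|_2^2}{\delta}\,\frac{F_{B_\alpha}(\xi_1)}{v_\alpha(k\Theta)}
=(1+O(\eta))\,\frac{(w(\xi_1)+\eta)\,F_{B_\alpha}(\xi_1)}{F_{B_\alpha}(\xi_1)+\eta}.$$
The right side is $w(\xi_1)+O(\sqrt\eta)$ wherever all
$F_{B_\alpha}(\xi_1)\ge\sqrt\eta$. The measure of the remaining set tends to
zero with $\eta$, since each $F_{B_\alpha}$ has finitely many zeros.

Together with \eqref{error}, this shows that $F_S(\xi)$ is as close as we wish
to $w(\xi_1)$ in measure, when $\eta$ is small and $M$ is large. Projecting $S$
to $\Z$ by $\pi_q$ with large $q$ gives (a), (b) and (c). The theorem is proved.

\section{Flat almost Sidon sets}

Fix $H\ge0$. A vector of $\Z^d$ is \emph{short} if it has the form
$(t,0,\dots,0)$ with $|t|\le H$. A set is \emph{separated} if none of its nonzero
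differences is short. A pair $(b,b')\in B\times B'$ is \emph{ambiguous} if there
is another pair $(c,c')\in B\times B'$ such that $(c-b)-(c'-b')$ is short. Let
$\kappa(B,B')$ be the proportion of ambiguous pairs. These notions are preserved
by $\pi_q$ for large $q$. For example, if $H=0$ and $S$ is Sidon with $|S|\ge2$,
then $\kappa(S,S)=1/|S|$.

\begin{st}{Theorem 5.1}
Let $A=-A\subset\T$ be measurable, $H\ge0$ and $\eps>0$. There is a finite
separated set $S\subset\Z$, $|S|\ge2$, such that
$$\kappa(S,S)<\eps,\qquad\lambda\{|F_S-1_A|>\eps\}<\eps .$$
\end{st}

The set $S$ will be a union of many pieces whose Fourier transforms are large on
almost disjoint sets, with few ambiguous pairs between different pieces.
Theorem 4.1 lets us work with random pieces.

A \emph{random set} $\B$ will always take finitely many values, each finite and
nonempty. We put $w_{\B}=\E F_{\B}$. For two random sets, $\kappa$ denotes the
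mean of $\kappa$ over independent samples.

Let $p$ be an odd prime. Divide the $p+1$ directions in $\mathbf F_p^2$ into two
equal classes, labelled $+$ and $-$. Let $\ell_\pm$ be a uniformly random affine
line with direction in the corresponding class. We regard it as a subset of the
square $\{0,\dots,p-1\}^2\subset\Z^2$.

\begin{st}{Lemma 5.2}
There is an even real trigonometric polynomial $g=g_p$ on $\T^2$ such that
$|g|\le1$, $\int g=0$, $\|g\|_2\to2/3$ as $p\to\infty$, and
$$\|w_{\ell_\pm}-(1\pm g)\|_1\le2/p .$$
\end{st}

Proof. For $u\in\mathbf F_p^2$ let
$\phi_u(\zeta)=p^{-4}\big|\sum_ye(y\cdot(\zeta+u/p))\big|^2$, where $y$ runs
over the square. Then $\sum_u\phi_u=1$ and $\int\phi_u=p^{-2}$. The mean of
$F_\ell$ over the $p$ lines with direction $D$ is
$p\sum_{u\in D^\perp}\phi_u$.

For $u\ne0$ let $\chi(u)=\pm1$ be the label of the direction $u^\perp$, and put
$g=\sum_{u\ne0}\chi(u)\phi_u$. This function is even, $|g|\le1$ and $\int g=0$.
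Moreover,
$$w_{\ell_\pm}=p\phi_0+\frac p{p+1}(1-\phi_0\pm g),$$
which gives the $L_1$ estimate.

Let $d\ne0$ and $|d_1|,|d_2|<p$. Exactly one of $w_{\ell_+},w_{\ell_-}$ has a
nonzero Fourier coefficient at $d$, equal to
$\frac2{p+1}(1-|d_1|/p)(1-|d_2|/p)$. Since
$w_{\ell_+}-w_{\ell_-}=\frac{2p}{p+1}g$, we get
$$\|g\|_2^2\to\Big(\int_{-1}^1(1-|x|)^2dx\Big)^2=\frac49 .$$
The lemma is proved.

\begin{st}{Lemma 5.3}
Let $\B_1,\dots,\B_K$ be random separated subsets of $\Z^d$, let
$a_1,\dots,a_K$ be bounded even real measurable functions on $\T^d$, and let
$\eps>0$. For some $d'$ there are an even function $Z$ on $\T^{d'}$ with
standard normal distribution and random separated sets
$\B_i'\subset\Z^{d+d'}$ such that
$$\Big\|w_{\B_i'}(\xi,\zeta)-w_{\B_i}(\xi)
\exp\Big(a_i(\xi)Z(\zeta)-\tfrac12a_i(\xi)^2\Big)\Big\|_1<\eps$$
and $\kappa(\B_i',\B_{i'}')<\kappa(\B_i,\B_{i'})+\eps$ for all $i,i'$.
\end{st}

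Proof. The normal densities with variance $1$ and means $a,a'$ are at
$L_1$-distance at most $|a-a'|$. So we may assume that each $a=a_i$ is a cosine
polynomial. It is then a real linear combination of the functions
$\cos^2(\pi x\cdot\xi)$, $x\in\Z^d$. For every small $t>0$ there is thus a
finitely valued random pair $(s,x)\in\{\pm1\}\times\Z^d$ with
$$\E\,s\cos^2(\pi x\cdot\xi)=ta(\xi).$$
Any unused probability is divided equally between $(1,0)$ and $(-1,0)$.

Given $(s,x)$, sample a line $\ell_s$. For each of its points $y$ independently,
let $\varphi(y)$ be $0$ or $x$ with equal probabilities. Put
$\mathbf C=\{(\varphi(y),y):y\in\ell_s\}\subset\Z^d\times\Z^2$. Then
$$w_{\mathbf C}(\xi,\zeta)
=1+\E\big[\cos^2(\pi x\cdot\xi)\,(w_{\ell_s}(\zeta)-1)\big].$$
For each $\xi$ this function of $\zeta$ has integral $1$. By Lemma 5.2 it is
within $2/p$ of $1+ta(\xi)g(\zeta)$ in $L_1(\T^2)$.

Take a large $L$, a prime $p>L^2$ and $t=1/(\sqrt L\,\|g\|_2)$. Let
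$\mathbf C_1,\dots,\mathbf C_L$ be copies of $\mathbf C$, independent of each
other and of $\B_i$, each using its own factor $\Z^2$ in
$\Z^d\times(\Z^2)^L$. Put
$$\B_i'=\B_i+\mathbf C_1+\dots+\mathbf C_L .$$
The new coordinates of a point determine its summands in the $\mathbf C_l$. So
the sum is direct and $\B_i'$ is separated. Also $w_{\B_i'}$ is within $2L/p$,
in $L_1$, of
$$w_{\B_i}(\xi)\prod_{l\le L}\big(1+ta_i(\xi)g(\zeta_l)\big).$$

Put $Z_L=t\sum_lg(\zeta_l)$. By the law of large numbers, the logarithm of the
product over $l$ is $a_iZ_L-a_i^2/2+o(1)$ in measure as $L\to\infty$. The law of
$Z_L$ is continuous, and it tends to the standard normal law by the central
limit theorem. Let $Z$ be the nondecreasing function of $Z_L$ that is exactly
standard normal. It is even, and $Z-Z_L\to0$ in measure. The products and the
exponentials are bounded in $L_2$, so their difference tends to zero in $L_1$.

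It remains to estimate $\kappa$. Sample $\B_i'$ and $\B_{i'}'$ independently.
With probability at least $1-2L/p$, their $l$th lines have different directions
for every $l$. Suppose this happens and $(c-b)-(c'-b')$ is short. In each factor
$\Z^2$, the vectors $c-b$ and $c'-b'$ have the same component. This component
lies in $(-p,p)^2$ and belongs to both directions modulo $p$, so it is zero.
Thus $b,c$ have the same summands in the $\mathbf C_l$, and so do $b',c'$. A
pair can therefore be ambiguous only if its part in $\B_i\times\B_{i'}$ is
ambiguous. Hence $\kappa$ increases by at most $2L/p$. The lemma is proved.

\medskip
\textbf{Proof of Theorem 5.1.} Fix an integer $K>\max(2,4/\eps)$, and then a
small $\eta>0$.

\textbf{Random pieces.} Partition $\R$ into intervals $I_1,\dots,I_K$ of
standard Gaussian measure $1/K$. Approximate $K1_{I_i}$, in $L_1$ of this
measure, by a smooth positive function $f_i$ that has mean $1$ and is constant
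near each of $\pm\infty$.

Let $W$ be Brownian motion, and put
$b_i(t,x)=\partial_x\log\E f_i(x+W_{1-t})$. This function is bounded and
continuous on $[0,1]\times\R$. It\^o's formula gives
$$f_i(W_1)=\exp\Big(\int_0^1b_i(t,W_t)\,dW_t-\frac12\int_0^1b_i(t,W_t)^2dt\Big).$$
Replace both integrals by left Riemann sums. For large $N$ and independent
standard normal $Z_1,\dots,Z_N$, the variable $f_i((Z_1+\dots+Z_N)/\sqrt N)$ is
then arbitrarily close in probability to
$$\prod_{s=1}^N\exp\big(a_{i,s}Z_s-\tfrac12a_{i,s}^2\big),\qquad
a_{i,s}=\frac1{\sqrt N}\,b_i\Big(\frac{s-1}N,\frac{Z_1+\dots+Z_{s-1}}{\sqrt N}\Big).$$

Start from $\B_i=\{0\}\subset\Z$ and apply Lemma 5.3 successively with
$a_{i,1},\dots,a_{i,N}$. Each application supplies the next $Z_s$ as an even
function of new coordinates. So the $Z_s$ are independent and the $a_{i,s}$ are
even. The $L_1$ errors at most add, since each new factor has mean $1$ in the
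new coordinates.

Apply the lemma once more, with all $a_i=c\,1_{\T\setminus A}(\xi_1)$ and $c$
large. The corresponding factor is close in measure to $1_A(\xi_1)$. Then
project to $\Z$, using \eqref{proj}. We obtain random separated sets
$\B_1,\dots,\B_K\subset\Z$ with $\kappa(\B_i,\B_{i'})<\eta$ and the following
property:

\medskip\noindent
$(*)$ outside a set of measure $\eta$, one of the numbers $w_{\B_i}(\xi)$ is
within $\eta$ of $K1_A(\xi)$, and all the others are less than $\eta$.

\medskip
\textbf{Assembling the set.} Let $D\ge1$ bound the diameters of all values of
all the $\B_i$. Choose $S_1,\dots,S_K\subset\Z$ successively, applying
Theorem 4.1 to $w_{\B_i}$ with accuracy $\eta$ and with
$$R_i=H+D+\sum_{l<i}\diam S_l .$$

These sets may have very different sizes. To equalize them, take a large $M$ and
apply Theorem 4.1 to the single set $\{0\}$, with $M/|S_i|$ in place of $M$. We
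get sets $G_i\subset\Z$ such that $|S_i||G_i|/M$ is within $\eta$ of $1$, and
$|F_{G_i}-1|<\eta$ outside a set of measure $\eta$. Let
$\mathbf e_1,\dots,\mathbf e_K$ be the standard basis of $\Z^K$, and put
$$S=\bigcup_{i\le K}\big\{(s,\,g\mathbf e_i,\,2^i):\ s\in S_i,\ g\in G_i\big\}
\subset\Z\times\Z^K\times\Z .$$
This set is separated. The Fourier transform of its $i$th piece has squared
modulus $|S_i||G_i|F_{S_i}(\xi)F_{G_i}(\zeta_i)$. By $(*)$, $F_S$ is arbitrarily
close in measure to $1_A(\xi)$ when $\eta$ is small.

A random pair $(b,b')\in S\times S$ lies in a single piece with probability at
most $2/K$. Otherwise, by symmetry, let $b$ lie in piece $l$ and $b'$ in piece
$i>l$. Suppose $c,c'\in S$ and $(c-b)-(c'-b')$ is short. The last coordinate
shows that $c,c'$ lie in pieces $l,i$ respectively, since the powers of $2$ form
a Sidon set. The middle coordinates then show that $c-b$ and $c'-b'$ lie on the
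first axis.

For the first coordinates we have $|c_1'-b_1'|\le H+\diam S_l\le R_i$, so
$b_1',c_1'$ lie in one tile of $S_i$. Then $|c_1-b_1|\le H+D\le R_l$, so
$b_1,c_1$ lie in one tile of $S_l$. Thus $(b,b')$ is ambiguous only if
$(b_1,b_1')$ is ambiguous for these two tiles.

A random point of $S_i$ is uniform in its tile, and by Theorem 4.1(b) the tile
has type $\alpha$ with probability at most $2p_\alpha$. Hence
$\kappa(S,S)\le2/K+4\eta<\eps$. Projection to $\Z$ completes the proof.

\section{Tensor roots with simple absolutely continuous spectrum}

\begin{st}{Theorem 6.1}
Let $A=-A\subset\T$ be measurable, possibly empty, with $\lambda(A)<1$. There is
a family of rank-one automorphisms $T_t$, $\lambda(A)<t\le1$, of an infinite
measure space with the following properties.

{\rm(a)} The spectrum of $T_t$ is simple, and its type is the restriction of
$\lambda$ to a set $A(t)\supset A$ of measure $t$. In particular, $T_1$ has
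simple Lebesgue spectrum.

{\rm(b)} For all $s,t$, including $s=t$, the product $T_s\times T_t$ is
isomorphic to the planar shift.
\end{st}

\textbf{Remark.} The $T_t$ are mixing and pairwise spectrally non-isomorphic.
One cannot in general have $A(t)=A$: the measures $\sigma_j$ tend weakly to
$\lambda$, so the spectral type charges every arc. We do not describe all
possible sets $A(t)$, and the theorem says nothing about rank-one automorphisms
of a probability space.

\medskip
Proof. Consider the nonempty finite strictly increasing sequences of rationals
in $(\lambda(A),1)$. Number them by $j=1,2,\dots$ so that each comes after its
initial segments. Let $t_j$ be the last term of sequence $j$, and let $j^-$ be
the number of the sequence obtained by deleting this term. The empty sequence
gets the number $0$. Put $t_0=\lambda(A)$, $A_0=A$ and $h_1=1$.

At step $j$ put $R_j=|S_1|\cdots|S_{j-1}|$ and
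$\eps_j=\min(2^{-j}/R_j,\ t_j-t_{j^-})$. Apply Theorem 5.1 to $A_{j^-}$ with
$H=2h_j$. It gives a separated set $S_j$, with $\min S_j=0$, such that
$\kappa(S_j,S_j)<\eps_j$ and the symmetric set
$$C_j=\{|F_{S_j}-1_{A_{j^-}}|>\eps_j\}$$
has measure less than $\eps_j$. Choose a symmetric set
$A_j\supset A_{j^-}\cup C_j$ of measure $t_j$, and put
$$h_{j+1}=\max S_j+h_j+jR_{j+1}^2 .$$

For each $t$ fix a strictly increasing sequence of rationals in $(\lambda(A),t)$
tending to $t$. Let $\gamma$ be the set of numbers of its initial segments. The
construction $T_t$ has heights $h_j$ and $\mu(E_1)=1$. It uses the set $S_j$ at
stages $j\in\gamma$ and the set $\{0\}$ at all other stages. These dummy stages
only add spacers. The measure is infinite, since
$\mu(X_j)\ge h_j/R_j\to\infty$. Put $A(t)=\bigcup_{j\in\gamma}A_j$.

\textbf{Proof of (a).} For $j\in\gamma$ let
$\Pi_j=\prod_{i\in\gamma,\,i\le j}F_{S_i}$. These functions have integral $1$.
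Let $j\in\gamma$ and $i=j^-\ne0$, so that $\Pi_j=\Pi_iF_{S_j}$.

Outside $A_i$ we have $F_{S_i}\le\eps_i$, so the integral of $\Pi_i$ there is at
most $2^{-i}$. Its integral over $C_j$ is at most $2^{-j}$, because
$\Pi_i\le R_j$. On $A_i\setminus C_j$ we have $F_{S_j}\ge1-2^{-j}$. Therefore
$$\|\Pi_j-\Pi_i\|_1=2\int(\Pi_i-\Pi_j)_+\,d\lambda\le2(2^{-i}+2^{1-j}).$$
So $\Pi_j$ converges in $L_1$ to a function $\rho$, and $\sigma_1=\rho\lambda$
by \eqref{riesz}.

Outside $A(t)$ every factor satisfies $F_{S_j}\le2^{-j}$, and $\rho=0$. Almost
every point of $A(t)$ lies in only finitely many $C_j$ and is a zero of no
factor. At such a point $|F_{S_j}-1|\le2^{-j}$ for all large $j\in\gamma$, so
$\rho>0$. Thus $\sigma_1\sim\lambda|_{A(t)}$.

An ergodic automorphism of an infinite measure space has no eigenfunctions in
$L_2$, so the measures $\sigma_j$ have no atoms. By \eqref{riesz}, $\sigma_1$ is
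$\sigma_j$ multiplied by a polynomial with finitely many zeros. Hence
$\sigma_j\sim\sigma_1$ for all $j$, and (a) follows.

\textbf{Proof of (b).} Write $T=T_s$ and $T'=T_t$. For
$(x,x')\in X_p\times X_p'$ and $j\ge p$, let $b_j,b_j'$ be the columns of stage
$j$ containing $x,x'$. The pair $(b_j,b_j')$ is uniformly distributed and is
independent of the levels of $x,x'$ in the towers of stage $p$.

This pair is ambiguous, for $H=2h_j$, with probability at most $2^{-j}$. If both
constructions use $S_j$, this holds by the choice of $S_j$. Otherwise there are
no ambiguous pairs, since $S_j$ is separated. So the set
$Y_p\subset X_p\times X_p'$ of points with no ambiguous pair at any stage
$j\ge p$ has relative measure at least $1-2^{1-p}$ in each product of levels. In
particular, the sets $Y_p$ cover almost all of $X\times X'$.

Let $(x,x')\in Y_p$, $m>0$ and $(T^mx,T'^mx')\in X_p\times X_p'$. Denote the
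columns of the latter pair by $c_j,c_j'$. For large $j$ we have
$(c_j,c_j')=(b_j,b_j')$, since the number of spacers at the top of the towers
tends to infinity. If $j\ge p$ were the last stage where these pairs differ, we
would have
$$|m-(c_j-b_j)|<h_j,\qquad|m-(c_j'-b_j')|<h_j,$$
and $(b_j,b_j')$ would be ambiguous. So the pairs agree at all stages $j\ge p$,
and $T^mx$ lies exactly $m$ levels above $x$ in $X_p$.

It follows that each set $Y_p\cap(T^lE_p\times X_p')$, $0\le l<h_p$, is
wandering. These sets cover almost all of $X\times X'$. Hence $T\times T'$ is
dissipative:
$$X\times X'=\bigsqcup_{i\in\Z}(T\times T')^iW$$
for some set $W$. The measure of $W$ is at least that of any wandering set, so
it is at least $(1-2^{1-p})h_p/R_p^2\to\infty$. Thus $W$ is isomorphic to the
strip $[0,1)\times\R$, and $T\times T'$ is isomorphic to the planar shift. The
theorem is proved.

\section{A remark on polynomial rigidity}

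It is asked in \cite[\S4]{R24} whether polynomial rigidity with positive
coefficients and positive exponents forces singular spectrum. The answer is no:
the next statement applies to every ergodic automorphism of an infinite measure
space, and in particular to $T_1$.

\begin{st}{Proposition 7.1}
Let $U$ be a unitary operator without nonzero fixed vectors. There are
polynomials $P_j(z)=\sum_{n>j}a_{j,n}z^n$ with $a_{j,n}\ge0$ such that
$P_j(U)f\to f$ for all $f$ in a dense subspace.
\end{st}

Proof. Let $\Gamma_j=\{|z|=1,\ |z-1|\ge1/j\}$. By Runge's theorem and symmetry
there is a polynomial $R$ with real coefficients such that $|z^{j+1}R-1|<1/j$ on
$\Gamma_j$. Let $R^*$ be obtained by replacing its coefficients by their moduli.

On the circle, the real part of $K(z)=1+2\sum_{0<l<N}(1-l/N)z^l$ is the Fej\'er
kernel. It is less than $1/4$ on $\Gamma_j$ for large $N$. For $c>0$ the
function $\exp(c(K-1/2))$ then has nonnegative Taylor coefficients, constant
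term at least $1$, and modulus at most $e^{-c/4}$ on $\Gamma_j$.

Take $c$ large and let $Q$ be a long Taylor polynomial of this function. Then
$P_j=z^{j+1}(R+R^*Q)$ has nonnegative coefficients, and $|P_j-1|<2/j$ on
$\Gamma_j$. The vectors whose spectral measure is carried by some $\Gamma_j$
form the required dense subspace. The proposition is proved.

\medskip
\noindent Keywords: Sidon automorphisms, rank one, flat polynomials, simple
Lebesgue spectrum, tensor roots.

\end{document}
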